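\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sg}{\mathsf g}
\newcommand{\sj}{\mathsf j}

\begin{document}

\title{\Large\bf Large-time Behavior of Solutions to the Evaporation and Condensation Problem of the Boltzmann Equation}
\author{Claude}
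\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the hard-sphere Boltzmann equation on the half line, with prescribed incoming data and a Maxwellian far field, both close to one equilibrium. Except for supersonic condensation, such data generally admit no small steady solution. We prove that the solution still exists for all time and converges uniformly to the superposition of a steady boundary layer and outgoing rarefaction, contact and shock waves. For flows normal to the wall, the result covers all small data when the Mach number of the equilibrium is not $0$ or $\pm1$. At Mach number $0$ it covers weak evaporation and condensation outside a thin set of data. At Mach number $\pm1$ it covers the expansive flows, in which a degenerate layer may stay attached to a rarefaction wave. The proof combines wave interaction estimates with an entropy method that uses no derivative of the solution.
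\end{abstract}

{\bf AMS SC2020:} 35Q20, 35B40, 76P05

\section{Introduction}

We consider the Boltzmann equation for hard spheres on $\R_+=(0,\infty)$,
\begin{equation}\label{B}
\begin{cases}
F_t+\xi_1F_x=Q(F,F),& t>0,\ x>0,\ \xi=(\xi_1,\xi_\perp)\in\R^3,\\
F(t,0,\xi)=F_b(\xi),&\xi_1>0,\\
F(0,x,\xi)=F_{\rm in}(x,\xi)\to M[U_+](\xi)&\text{as }x\to\infty,
\end{cases}
\end{equation}
where
\[
Q(F,F)=\int_{\R^3}\int_{S^2}|(\xi-\xi_*)\cdot\Omega|\,(F'F_*'-FF_*)\,d\Omega\,d\xi_*=Q^+(F,F)-\nu[F]F .
\]
We regard $Q$ and its gain and loss parts $Q^\pm$ as symmetric bilinear maps. With $\phi=(1,\xi,|\xi|^2/2)$, the Maxwellian with moments $U=\int\phi M[U]\,d\xi$ is
\[
M[U]=\rho(2\pi\theta)^{-3/2}e^{-|\xi-u|^2/2\theta},\qquad
U=\big(\rho,\ \rho u,\ \tfrac32p+\tfrac12\rho|u|^2\big),\qquad p=\rho\theta .
\]
When $F_b$ is a Maxwellian at rest, \eqref{B} describes a vapor that evaporates from, or condenses on, its plane condensed phase. The associated Euler system is
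\begin{equation}\label{Euler}
U_t+A(U)_x=0,\qquad A(U)=\int\xi_1\phi M[U]\,d\xi .
\end{equation}
Its characteristic speeds are $\lambda_{1,3}(U)=u_1\mp\sqrt{5\theta/3}$ and $\lambda_2(U)=u_1$. The signed Mach number is $\mathcal M=u_1/\sqrt{5\theta/3}$.

The steady version of \eqref{B} is well understood near equilibrium. The linear theory is due to Bardos--Caflisch--Nicolaenko \cite{BCN} and Coron--Golse--Sulem \cite{CGS}. Ukai--Yang--Yu \cite{UYY1} showed that a small nonlinear Knudsen layer requires $0$, $1$, $4$ or $5$ solvability conditions, according as $\mathcal M<-1$, $-1<\mathcal M<0$, $0<\mathcal M<1$ or $\mathcal M>1$. For the values $\mathcal M=0,\pm1$ and the transitions across them, see \cite{Golse,LY,BG,JLWY}. Layers with $\mathcal M<-1$ are stable \cite{UYY2,SSZ}, and pointwise convergence to a given layer is studied in \cite{DWY}. The recent paper \cite{CCD} treats zero Mach number at infinity, and describes the stability question for general Mach numbers as largely open.

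These time-dependent results concern data for which a steady state exists. For $\mathcal M>-1$ such data are exceptional. The computations of Sone, Aoki and their collaborators (see \cite{ASY} and \cite[Chapters 6, 7]{Sone}) indicate what happens otherwise. The wall emits shock, contact and expansion waves, and these change the state seen by the wall until a steady layer becomes possible. To our knowledge this picture has not been proved. On the whole line, single waves were treated in \cite{LY04,LYYZ,HXY}, and Wang--Yu \cite{WY} proved the stability of a rarefaction--contact--shock pattern. Those proofs estimate derivatives of the solution. This is not possible for \eqref{B}, whose solutions are singular at grazing velocities and generally discontinuous.

For the Navier--Stokes inflow problem, Qin--Wang \cite{QW} proved the stability of the superposition of a degenerate boundary layer, two rarefaction waves and a viscous contact wave. A viscous shock was recently included in \cite{HKLO}. The key idea of \cite{QW} is that the waves need not separate. It is enough that their interactions decay faster than $t^{-3/4}$ in $L^1$. The layer is then handled by a Poincar\'e-type inequality at the wall \cite{NK}, and the contact wave by a heat kernel estimate \cite{HLM}. In this paper we carry that idea over to \eqref{B}. The result is roughly the following; see Theorem \ref{main}.

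\medskip
$\bullet$ Let $F_b$ and $M[U_+]$ be even in $\xi_\perp$ and close to a Maxwellian of Mach number $\mathcal M$. No solvability condition is imposed. If $\mathcal M\ne0,\pm1$, every solution that starts near $M[U_+]$ is global. It converges to a steady layer joining $F_b$ to some state $U_*$, followed by the waves of the Riemann solution from $U_*$ to $U_+$. The same holds for $\mathcal M=0$ unless the mass flux through the wall is exceptionally small, and for $\mathcal M=\pm1$ unless the sonic wave is compressive.
\medskip

Three points make a proof without derivatives possible. First, we use an entropy that equals Boltzmann's near equilibrium and is quadratic elsewhere. It cancels the quadratic fluid part of the collision term, and needs no lower bound on the layer. Second, the contact wave is placed in the mass coordinate of the solution itself, while the other waves stay in Eulerian coordinates. Third, the fluid dissipation is measured in $H^{-1}$ after extension by zero. This gives the Poincar\'e-type inequality at the wall. At low frequencies it also gives the exact Navier--Stokes dissipation, which is what the shift method of Kang--Vasseur(--Wang) \cite{KV,KVW} needs for shocks.

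Section 2 constructs the waves and states the theorem. Section 3 contains the interaction estimates, the energy estimates and the end of the proof.

\medskip
\noindent\emph{Notations.} The letters $c,C$ denote positive constants independent of time and of the small data. We write $\jx=(1+|\xi|^2)^{1/2}$, $D=\partial_t+\xi_1\partial_x$ and $L_U=2Q(M[U],\cdot)$. A function $h(\xi)$ is \emph{microscopic} if $\int\phi h\,d\xi=0$. For the Maxwellian $\mu$ fixed below,
\[
|h|^2=\int\frac{h^2}{\mu}\,d\xi,\qquad |h|_\pm^2=\int\jx^{\pm1}\frac{h^2}{\mu}\,d\xi,\qquad |h|_\infty=\operatorname*{ess\,sup}_\xi\frac{\jx^4|h|}{\sqrt\mu}.
\]
The norms $\|\cdot\|$, $\|\cdot\|_\pm$ are the corresponding $L^2_x$ norms, and $\|\cdot\|_\infty$ is the $L^\infty_x$ norm of $|\cdot|_\infty$. For functions of $x$ alone, $\|\cdot\|$ is the $L^2$ norm. For functions of $\xi$, $O(\cdot)$ refers to $|\cdot|_+$ unless stated otherwise.

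\section{Preliminaries and Main Result}

Fix a reference state $U_e$ with velocity $(u_e,0,0)$. Write $M_e=M[U_e]$, $M_e'=M'[U_e]$, $L_e=L_{U_e}$ and $\lambda_i=\lambda_i(U_e)$. We assume, with $\delta>0$ small, that
\begin{equation}\label{data}
F_b\text{ and }M[U_+]\text{ are even in }\xi_\perp,\qquad
|U_+-U_e|+\sup_{\xi_1>0}M_e^{-3/4}|F_b-M_e|\le\delta .
\end{equation}
All wave profiles will be even in $\xi_\perp$. The initial data need not be.

As in \cite{LYYZ}, we use a colder Maxwellian as a weight, namely $\mu(\xi)=\tau^3M_e(\tau\xi)$ with $\tau>1$. It has the same Mach number as $M_e$, and $|M_e-\mu|_\infty\le C(\tau-1)$. The following facts are classical \cite{Glassey,GPS}; by scaling, their constants are uniform for $\tau$ near $1$. We have
\begin{equation}\label{Q}
|Q^\pm(h,h')|_-\le C|h|_+|h'|_+,\qquad |\jx^{-1}Q^\pm(h,h')|_\infty\le C|h|_\infty|h'|_\infty .
\end{equation}
Moreover $2Q(\mu,\cdot)=-\nu+\cK$, where $\nu\sim\jx$ and $\mu^{-1/2}\cK\mu^{1/2}$ is compact on $L^2$, with kernel bounded by $C|\xi-\xi'|^{-1}e^{-c|\xi-\xi'|^2}$. For microscopic $h$ and $U$ near $U_e$,
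\begin{equation}\label{L}
-\int\frac{hL_Uh}{M[U]}\,d\xi\ge c\int\frac{\jx h^2}{M[U]}\,d\xi,\quad
-\int\frac{hL_Uh}{\mu}\,d\xi\ge c|h|_+^2,\quad
|L_U^{-1}h|_\infty\le C|\jx^{-1}h|_\infty .
\end{equation}
The last two bounds are classical for $M[U]=\mu$, and they persist by \eqref{Q} if $\tau-1$ is small.

We fix $\tau$ so close to $1$ that this perturbation argument, and those in Lemmas \ref{lin} and \ref{sup}, work for both $\tau$ and $\tau^2$. We also require $M_e^{3/4}\le Ce^{-c|\xi|^2}\sqrt\mu$ for both values. For $U$ near $U_e$ we then have the Gaussian margin
\begin{equation}\label{margin}
\mu\le Ce^{-c|\xi|^2}M[U].
\end{equation}

For $v\in\R^5$ let $\varphi_v=M_e'v/M_e$, which is a collision invariant. Put $(v,v')_e=\int\varphi_v\varphi_{v'}M_e\,d\xi$. Then $(v,A'(U_e)v')_e=\int\xi_1\varphi_v\varphi_{v'}M_e\,d\xi$ is symmetric. Let $r_1,r_2,r_3$ be the eigenvectors of $A'(U_e)$ without tangential momentum, with $\nabla\lambda_i\cdot r_i=1$ for $i=1,3$. Set $N_i=(r_i,r_i)_e$, and write the orthogonal decomposition as $v=\alpha_i(v)r_i+v^{\perp i}$. The number $\lambda_i(U)$ is a critical value of $\int\xi_1\varphi^2M[U]\big/\int\varphi^2M[U]$ on the collision invariants. Differentiating it along $r_i$ gives
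\begin{equation}\label{gnl}
\int(\xi_1-\lambda_i)\varphi_{r_i}^3M_e\,d\xi=N_i,\qquad i=1,3 .
\end{equation}
The Navier--Stokes dissipation form $\cB\ge0$ and the viscosities $\kappa_i$ are defined by
\[
\cT v=L_e^{-1}\big(\xi_1M_e'v-M_e'A'(U_e)v\big),\qquad
\cB(v)=-\int\frac{\cT v\,L_e\cT v}{M_e}\,d\xi,\qquad \kappa_i=\frac{\cB(r_i)}{N_i}.
\]
Here $\kappa_i>0$, because $\xi_1\varphi_{r_i}$ is a cubic polynomial and so is not a collision invariant.

\subsection{Boundary layer solution}

The layer solves
\begin{equation}\label{steady}
\xi_1F_x=Q(F,F).
\end{equation}
It has a fast part and, if some $\lambda_j$ vanishes, possibly a slow part. We begin with the latter.

\begin{lemma}\label{slow}
Let $\lambda_j=0$ and $k(U)=\alpha_j(U-U_e)$. There are $C^3$ maps $\cC(k,y)$ and $\cV(k,y)$, defined near $(0,A(U_e))$, such that $\cC(k(x),y)$ solves \eqref{steady} whenever $k_x=\cV(k,y)$. They satisfy $\cC(k(U),A(U))=M[U]$ and $\cV(k(U),A(U))=0$. If $y=A(U_*)$, $k_*=k(U_*)$ and $|k|+|U_*-U_e|=O(\delta)$, then
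\[
\cV=(\kappa_j^{-1}+O(\delta))\Delta(k),\qquad \partial_k\cC=M_e'r_j+O(\delta),\qquad \cC-M\Big[\int\phi\,\cC\,d\xi\Big]=O(|\cV|).
\]
Here $\Delta(k_*)=0$ and $\Delta'(k_*)=(1+O(\delta))\lambda_j(U_*)$. If $j\ne2$, then $\Delta''=1+O(\delta)$. If $j=2$, then $\Delta=(1+O(\delta))\lambda_2(U_*)(k-k_*)$.
\end{lemma}

\begin{proof}
We use the center manifold theorem of Pogan--Zumbrun \cite[Section 1.2]{PZ}; see also \cite{LY}. Near $M_e$, equation \eqref{steady} has a locally invariant manifold of any finite smoothness in $L^2(\jx M_e^{-3/2}d\xi)$. It contains all nearby Maxwellians and is tangent to the center subspace of the linearized equation. Their Hilbert space construction applies unchanged to the invariant subspace of functions even in $\xi_\perp$.

In that subspace the center subspace consists of the functions $h=M_e'v+\varkappa\cT r_j$, $\varkappa\in\R$. The linear solution through $h$ is $h+\varkappa xM_e'r_j$. The flux of $h$ is $A'(U_e)v+\varkappa\int\xi_1\phi\cT r_j$, and its $\alpha_j$-component is $-\kappa_j\varkappa$. Hence $k=k(\int\phi F)$ and the conserved flux $y=\int\xi_1\phi F$ are coordinates on the manifold. This defines $\cC$ and $\cV$. At the base point, $\partial_k\cC=M_e'r_j$ and $\partial_y\cV\,r_j=-1/\kappa_j$.

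By the implicit function theorem, the equations $A(\hat U)=y+\Delta r_j$ and $k(\hat U)=k$ determine $\hat U(k)$ and $\Delta(k)$. At $(k,y+\Delta r_j)$ we have $\cV=0$ and $\cC=M[\hat U]$. The displayed formulas follow from the mean value theorem. Next, apply the left $j$-eigenvector of $A'(\hat U)$ to $A'(\hat U)\hat U'=\Delta'r_j$. This shows that $\Delta'$ equals $\lambda_j(\hat U)$ times a smooth factor $1+O(\delta)$, which settles the case $j\neq2$. For $j=2$, the mass flux gives $\lambda_2(\hat U)=(1+O(\delta))\lambda_2(U_*)+O(|\Delta|)$, and we integrate from $k_*$.
\end{proof}

Let $I=\{i:\lambda_i\ge0\}$. Let $\cZ_\pm$ be the spaces of functions of $(x,\xi)$, even in $\xi_\perp$, with norms $\big|\,\|e^{\sigma x}h\|_{L^2_x\cap C_0}\big|_\pm$. Here $C_0$ denotes the continuous functions on $[0,\infty)$ that vanish at infinity.

\begin{lemma}\label{lin}
For a suitable $\sigma>0$ and even data, the problem
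\[
\xi_1h_x=L_eh+S,\qquad h(0,\xi)+\sum_{i\in I}n_iM_e'r_i=h_b\quad(\xi_1>0)
\]
has a unique solution $(h,n)\in\cZ_+\times\R^I$, and $\|h\|_{\cZ_+}+|n|\le C(\|S\|_{\cZ_-}+|h_b|_+)$.
\end{lemma}

\begin{proof}
First replace $M_e$ by $\mu$ throughout. For $S=0$ we use the theorem of Coron--Golse--Sulem \cite{CGS}; see also \cite{Golse}. It gives a unique pair $(h,n)$ with $e^{\sigma x}|h|_+\in L^2$, bounded in terms of $|h_b|_+$, for all small $\sigma>0$.

To include a source, extend it by zero and take the Fourier transform. The operator $((i\zeta-\sigma)\xi_1+\nu)^{-1}\cK$ is compact and analytic in $i\zeta-\sigma$, and its norm tends to zero as $|\zeta|\to\infty$. By the analytic Fredholm theorem, $(i\zeta-\sigma)\xi_1+\nu-\cK$ is invertible uniformly in $\zeta\in\R$ for all but finitely many small $\sigma$. Fix such a $\sigma$. Plancherel's theorem gives a particular solution on $\R$ with $e^{\sigma x}|h|_+\in L^2$.

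Both solutions belong to $\cZ_+$, by a bootstrap as in \cite{GP}. Indeed, Young's inequality gives, for $p\le q$,
\[
\|e^{\sigma x}(\xi_1\partial_x+\nu)^{-1}S\|_{L^q_x}\le C\nu^{-1}(\nu/|\xi_1|)^{1/p-1/q}\|e^{\sigma x}S\|_{L^p_x}.
\]
By Schur's test, the kernel $|\xi_1|^{-1/4}|\xi-\xi'|^{-1}e^{-c|\xi-\xi'|^2}$ is bounded on $L^2$. So we pass from $L^2_x$ to $L^4_x$, and then to $C_0$. This proves the lemma for $\mu$, uniformly in $\tau$ by scaling. By \eqref{Q}, the problem for $M_e$ is a perturbation of size $O(\tau-1)$.
\end{proof}

\begin{proposition}[The wave pattern]\label{pattern}
Assume \eqref{data}. There are a state $U_-=U_e+O(\delta)$ and a solution $F_0=F^l+K$ of \eqref{steady} on $\R_+$, with $F_0(0,\xi)=F_b$ for $\xi_1>0$, such that:
\begin{enumerate}
\item[i)] The Riemann solution of \eqref{Euler} from $U_-$ to $U_+$ contains only waves of the families $i\in I$. We denote by $U_*$ its limit as $x/t\downarrow0$.
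\item[ii)] If $U_*=U_-$, then $F^l=M[U_*]$. Otherwise some $\lambda_j=0$, and $F^l=\cC(k(x),A(U_*))$ is the solution in Lemma \ref{slow} with $k(0)=k(U_-)$.
\item[iii)] $|K|_+\le C\delta e^{-\sigma x}$ and $\int\xi_1\phi K\,d\xi=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\in\R^I$ with $|n|\le C_1\delta$, Lax's wave curves give a state $U_-(n)=U_++\sum n_ir_i+O(\delta^2)$ that satisfies i). Define $F^l$ by ii). The flux $A(U_*)$ is continuous in $n$ by the Rankine--Hugoniot condition, and it equals $A(U_-)+O(\delta^2)$.

The velocity $\cV$ at $k(0)$ vanishes or points toward the rest point $k_*$. For a rarefaction or a contact wave, this follows from the formulas for $\Delta$. For a shock of speed $s\le0$, the relation $A(U_-)-A(U_*)=s(U_--U_*)$ gives $\cV=(\kappa_j^{-1}+O(\delta))s(k(0)-k_*)$. Hence $k$ is monotone on $\R_+$, with variation $O(\delta)$. It follows that
\[
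\big|\sup_x|F^l-M_e|\big|_+=O(\delta),\qquad F^l(0)=M[U_+]+\sum n_iM_e'r_i+O(\delta^2).
\]
Also $F^l$ and $F^l_x$ are continuous in $n$, locally uniformly in $x$.

By Lemma \ref{lin}, \eqref{Q} and the contraction principle, there is a small solution $(K,n')$ of
\begin{gather*}
\xi_1K_x=L_eK+2Q(F^l-M_e,K)+Q(K,K),\\
K(0)+\sum n_i'M_e'r_i=F_b-F^l(0)+\sum n_iM_e'r_i\qquad(\xi_1>0).
\end{gather*}
The last right side is $F_b-M[U_+]+O(\delta^2)$. Hence $\|K\|_{\cZ_+}+|n'|\le C\delta+C(C_1)\delta^2$, with $C$ independent of $C_1$. Since $e^{\sigma x}K$ vanishes at infinity, $n'$ is continuous in $n$. For $C_1=2C$ and small $\delta$, Brouwer's theorem gives a point with $n'=n$, which is the boundary condition. The flux of $K$ is constant and tends to zero, so it vanishes.
\end{proof}

Fix such a pattern, and let $\rho_*,u_*$ be the density and normal velocity of $U_*$. We treat three cases.

\medskip
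\noindent\textbf{Case A.} $\lambda_1\lambda_2\lambda_3\ne0$. No further condition is imposed.

\noindent\textbf{Case B.} $\lambda_2=0$ and $|u_*|\ge\delta^{5/4}$.

\noindent\textbf{Case C.} $\lambda_j=0$ for $j=1$ or $j=3$, and the $j$-wave in i) is not a shock.
\medskip

A nonconstant $F^l$ occurs in two situations, and in both it tends to $M[U_*]$. In Case B with $u_*<0$, Lemma \ref{slow} gives a \emph{thermal layer}:
\begin{equation}\label{thermal}
|k_x|\le C\delta\varsigma e^{-\varsigma x},\qquad \varsigma=c|u_*| .
\end{equation}
In Case C with $U_*\ne U_-$, we have $\lambda_j(U_*)\le0$ and $k_x\sim|\lambda_j(U_*)|(k_*-k)+(k_*-k)^2$. Thus $k_*-k\le C\delta(1+\delta x)^{-1}e^{-c|\lambda_j(U_*)|x}$, and we get a \emph{sonic layer}:
\begin{equation}\label{sonic}
0<k_x\le C\delta^2(1+\delta x)^{-2}.
\end{equation}
It is degenerate if $\lambda_j(U_*)=0$. In all cases we put
\[
U_0=\int\phi F^l\,d\xi,\qquad G_0=F_0-M[U_0],\qquad \gamma_0=|k_x|+\delta e^{-\sigma x},
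\]
with $k_x=0$ if $F^l$ is constant.

The part of the Riemann solution in $x>0$ has constant states $V_0=U_*,V_1,V_2,V_3=U_+$. Its $i$-wave joins $V_{i-1}$ to $V_i$ and may be trivial. For each wave we now define $F_i=M[U_i]+G_i$, with $G_i$ microscopic, and a majorant $\gamma_i$. Every wave starts at $x=\ell:=\delta^{-3/2}$. For an absent wave, $U_i=V_i$ and $G_i=\gamma_i=0$.

\subsection{Viscous contact wave}

Let $u_*>0$. For a solution $F$ of \eqref{B} close to $M_e$, put
\[
U=\int\phi\,(F-K)\,d\xi .
\]
In all cases, $\rho,u,p$ will from now on refer to this $U$. By Proposition \ref{pattern} iii), $\rho_t+(\rho u_1)_x=0$. Hence there is a Lipschitz mass coordinate $m$ with
\[
m_x=\rho,\qquad m_t=-\rho u_1,\qquad m(0,\ell)=0 .
\]
On functions of $(t,m)$ we have $D=\partial_t|_m+\rho(\xi_1-u_1)\partial_m$.

Let $p_c,u_c$ be the common pressure and normal velocity of $V_1,V_2$. Let $\check U(\Theta)$ be the state with these values and temperature $\Theta$. Then $(\xi_1-u_c)\partial_\Theta M[\check U]$ is microscopic. Define
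\[
\check G=L_{\check U}^{-1}\Big(\frac{p_c}{\Theta}(\xi_1-u_c)\partial_\Theta M[\check U]\Big),\qquad
\kappa(\Theta)=-\frac12\int\xi_1|\xi-u_ce_1|^2\check G\,d\xi>0 .
\]
Let $\Theta(m/\sqrt{1+t})$ be the self-similar solution of $\frac52\partial_t|_m\Theta=(\kappa(\Theta)\Theta_m)_m$ that joins the temperatures of $V_1$ and $V_2$. As in \cite{HXY}, for some $c_0>0$ and $n=1,2,3$,
\[
|\partial_m^n\Theta|\le C\delta(1+t)^{-\frac{n-1}2}\omega,\qquad
\omega:=\frac{e^{-c_0m^2/(1+t)}}{\sqrt{1+t}},\qquad \varpi:=\frac{\omega}{\sqrt{1+t}} .
\]
Let $U_2$ have temperature $\Theta$, density $\rho^d=p_c/\Theta$ and normal velocity $u^d=u_c+\frac{2}{5p_c}\kappa\Theta_m$. Put $G_2=\Theta_m\check G$ and $\gamma_2=\delta\omega$. Then
\begin{equation}\label{R2}
R_2:=DF_2-Q(F_2,F_2)=R^d+\big\{\rho(\xi_1-u_1)-\rho^d(\xi_1-u^d)\big\}\partial_mF_2 ,
\end{equation}
where $R^d=\partial_t|_mF_2+\rho^d(\xi_1-u^d)\partial_mF_2-Q(F_2,F_2)$ satisfies
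\begin{equation}\label{Rd}
|R^d|_-\le C\delta\varpi,\qquad \Big|\int\phi R^d\,d\xi\Big|\le C\delta(1+t)^{-1}\omega .
\end{equation}
The first bound holds because the terms linear in $\Theta_m$ cancel. For the second, $\partial_t|_m(1/\rho^d)=\partial_mu^d$, so the mass residual is zero. The function $\check G$ is odd in $\xi_1-u_c$ and carries no stress. By the equation for $\Theta$, the momentum and energy residuals are therefore bounded multiples of $\partial_t|_mu^d$.

If $u_*<0$ there is no contact wave, and we set $\omega=\varpi=0$ and $\Theta=\theta_e$.

\subsection{Rarefaction waves and shock profiles}

Suppose that the $i$-wave is a rarefaction. Let $k$ solve $k_t+kk_x=0$, with $k(0,x)$ rising from $\lambda_i(V_{i-1})\ge0$ to $\lambda_i(V_i)$. We take $k_x(0,\ell+x)$ to be a multiple of $x^{16}(1-x)^{16}\mathbf 1_{[0,1]}$. Let $U_i$ be the point of the rarefaction curve with $\lambda_i(U_i)=k$. It solves \eqref{Euler}, so we may define $G_i=L_{U_i}^{-1}DM[U_i]$. Put $\gamma_i=k_x$. Then
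\begin{equation}\label{rare}
\begin{gathered}
|DF_i-Q(F_i,F_i)|_-\le C(|k_{xx}|+k_x^2),\qquad 0\le k_x\le C\min\{\delta,(1+t)^{-1}\},\\
\big\||k_{xx}|+k_x^2\big\|_{L^1\cap L^\infty}\le C\min\{\delta,(1+t)^{-15/16}\}.
\end{gathered}
\end{equation}
Indeed, with $k_0=k(0,\cdot)$, along characteristics $k_x=k_0'/(1+tk_0')$ and $k_{xx}=k_0''/(1+tk_0')^3$. Moreover $k_x$ is unimodal and $|k_0''|\le C(k_0')^{15/16}$.

Suppose that the $i$-wave is a shock of speed $s_i$. Its profile was first constructed in \cite{CN}. We obtain the properties we need from Lemma \ref{slow}, applied in the frame that moves with speed $s_i$. There $\Delta$ has two zeros $k_l>k_r$, which correspond to $V_{i-1}$ and $V_i$. This gives a traveling wave $F_i^s(x-s_it,\xi)$ with
\begin{equation}\label{shock}
k_x=-\frac{1+O(\delta)}{2\kappa_i}(k_l-k)(k-k_r),\qquad \partial_xF^s_i=(M_e'r_i+O(\delta))k_x,\qquad k(0)=\frac{k_l+k_r}2 .
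\end{equation}
Put $F_i=F_i^s(x-\ell-s_it-X_i(t),\xi)$, and shift $k$ in the same way. The shift $X_i$ is defined in \eqref{shift}. Let $U_i=\int\phi F_i\,d\xi$, $\gamma_i=|k_x|$ and $\delta_i=k_l-k_r$.

Rarefaction waves, shock profiles and sonic layers are called \emph{acoustic profiles}. Each belongs to a family $i\in\{1,3\}$ and is described by a monotone scalar $k$. Its moments are a function of $k$ with derivative $r_i+O(\delta)$. We let $\Gamma$ be the sum of $|k_x|$ over the acoustic profiles.

\begin{lemma}\label{point}
The layer $F_0$ and the profiles $F_i^s$ are within $C\delta$ of $M_e$ in $\|\cdot\|_\infty$, and they converge to their end states in $|\cdot|_\infty$. Also $\|\partial_xF_i^s\|_\infty<\infty$.
\end{lemma}

\begin{proof}
We carry out their construction with $\tau^2$ in place of $\tau$, so that polynomial weights cost nothing. In polar coordinates centered at $\xi$,
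\[
Q^+(h,h')(\xi)=C\int_{S^2}\int_{\Omega'\perp\Omega}\tilde h(\Omega)\tilde h'(\Omega')\,d\Omega'd\Omega,\qquad \tilde h(\Omega)=\int_0^\infty h(\xi+r\Omega)\,r\,dr .
\]
The Cauchy--Schwarz inequality gives $\|\tilde h\|_{L^2(S^2)}\le C\|\jx h\|_{L^2}$, and then $\sup|Q^+(h,h')|\le C\|\jx h\|_{L^2}\|\jx h'\|_{L^2}$. Maxwellian weights pass through $Q^+$ by the conservation laws.

Let $F$ be one of the profiles, $s$ its speed, and $M$ an end state. Then $h=F-M$ solves
\[
(\xi_1-s)h_x+\nu[F]h=Q^+(F+M,h)-\nu[h]M,\qquad \nu[F]\ge c\jx .
\]
In $|\cdot|_\infty$, the right side is $O(\delta)$ and tends to zero at the corresponding end. Integration from the wall or from infinity proves the claims on $h$. For $\partial_xF_i^s$, differentiate the equation and repeat the argument.
\end{proof}

\subsection{Superposition of the waves}

Define
\begin{equation}\label{ansatz}
\bar U=U_0+\sum_{i=1}^3(U_i-V_{i-1}),\qquad \bar M=M[\bar U],\qquad \bar G=\sum_{i=0}^3G_i,\qquad \bar F=\bar M+\bar G .
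\end{equation}
This is the comparison function used in the proof. The limiting waves $F_i^\infty$ are simpler.
\begin{itemize}
\item For a rarefaction, $F_i^\infty=M[U_i^r(x/t)]$, where $U_i^r$ is the centered Euler wave.
\item For a shock, $F_i^\infty=F_i^s(x-\ell-s_it-X_i(t),\xi)$.
\item For the contact wave, $F_2^\infty=M[\check U(\Theta(\tilde m/\sqrt{1+t}))]$, where $\tilde m=\int_0^x\!\int F\,d\xi\,dx'-\rho_*u_*t$.
\item For an absent wave, $F_i^\infty=M[V_i]$.
\end{itemize}

\begin{theorem}[Convergence to the wave pattern]\label{main}
For every $U_e$ there is $\delta_0>0$ with the following property. Let $F_b,F_{\rm in}\ge0$. Assume \eqref{data}, one of Cases A, B, C, and
\[
\delta+\big\|M_e^{-3/4}(F_{\rm in}-M[U_+])\big\|_{(L^2\cap L^\infty)(\R_+\times\R^3)}\le\delta_0 .
\]
Then \eqref{B} has a global mild solution $F\ge0$, unique among those for which $\|F-M_e\|_\infty$ stays small. There are shifts $X_i$ with $\dot X_i(t)\to0$ such that
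\begin{equation}\label{limit}
\lim_{t\to\infty}\Big\|F(t)-F_0-\sum_{i=1}^3\big(F_i^\infty(t)-M[V_{i-1}]\big)\Big\|_\infty=0 .
\end{equation}
\end{theorem}

No regularity or compatibility of the data is required. In particular, the uniform initial state $F_{\rm in}=M[U_+]$ is allowed.

\begin{remark}[Weak evaporation and condensation]
Let $u_e=0$, $F_b=M_e$ and $\delta=|U_+-U_e|$. Put $Z=p_+-p_e-\rho_e\sqrt{5\theta_e/3}\;u_{+1}$. Then $u_*=-c_*Z+O(\delta^2)$ with a constant $c_*>0$.

To see this, note that to first order $v=U_--U_e$ depends linearly on $U_+-U_e$, and is the limit of a linear layer with zero incoming data. The energy identity gives $(v,A'(U_e)v)_e<0$ unless $v=0$. So the pressure and velocity components of $v$ have opposite signs. The formula follows because $Z$ does not change across linear $2$- and $3$-waves.

Thus Case B holds whenever $|Z|\ge C\delta^{5/4}$. If $Z<0$, the limit is an evaporation layer, a contact wave and a $3$-wave. If $Z>0$, it is a condensation layer with a thermal tail, and a $3$-wave.
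\end{remark}

\begin{remark}
In Case C with $\lambda_1=0$, take $F_b=M[\tilde U]$. Then $U_-=\tilde U+O(\delta^2)$. If the $1$-rarefaction from $U_-$ crosses the speed $0$, we obtain a degenerate layer attached to a $1$-rarefaction, followed by a contact wave and a $3$-wave. This contains the kinetic counterpart of the pattern in \cite{QW}.
\end{remark}

\begin{remark}
The theorem does not cover $|u_*|<\delta^{5/4}$ at Mach number $0$, a compressive sonic wave at Mach number $\pm1$, or boundary and far-field data that are not even in $\xi_\perp$.
\end{remark}

\section{Stability Analysis}

\subsection{Wave interaction estimates}

In this subsection $0\le t\le T$ and $\delta\le\ve\ll1$. We assume
\begin{equation}\label{weak}
|U-U_e|+|\dot X_i|\le C\ve,\qquad X_i(0)=0,\qquad \int_0^T|(\rho u_1)(t,0)-\rho_*u_*|^2dt\le C .
\end{equation}
These bounds will follow from \eqref{apriori}. By Section 2,
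\begin{equation}\label{gam}
|\partial_tU_i|+|\partial_xU_i|+|G_i|_+\le C\gamma_i,\qquad \|\gamma_i\|_{L^1\cap L^\infty}+\|\bar F-M_e\|_\infty\le C\delta .
\end{equation}
Put $\gamma=\sum\gamma_i$, $\iota_i=|\bar U-U_i|+\sum_{j\ne i}\gamma_j$ and $\beta(t)=\iota_0(t,0)$. We write $\cR$ for any nonnegative function with
\begin{equation}\label{rem}
\|\cR(t)\|_{L^1\cap L^\infty}\le C\delta^{1/8}(1+t)^{-13/16}.
\end{equation}
This is the rate used in \cite{QW}. It follows from a bound by $C\min\{\delta,(1+t)^{-15/16}\}$.

\begin{lemma}[Wave interaction estimates]\label{inter}
We have $\sum_i\gamma_i\iota_i+\omega\iota_2\le\cR$, also when $c_0$ is replaced by $c_0/2$ in $\omega$. Moreover $\int_0^T\beta^2dt\le C\delta$ and $\omega(t,0)\le C\delta(1+t)^{-2}$.
\end{lemma}

\begin{proof}
The terms to be estimated are $O(\delta)$ in $L^1\cap L^\infty$, so only their decay is in question. They are bounded by sums over $i<j$ of
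\begin{equation}\label{pair}
\gamma_i|U_j-V_{j-1}|+\gamma_j|U_i-V_i|+\gamma_i\gamma_j ,
\end{equation}
possibly with $\omega$ in place of $\gamma_2$. We assign the speed $\lambda_0=0$ to the layer.

$\bullet$ \emph{Waves with $\lambda_i<\lambda_j$.} Cut the line at $x=\ell+(\lambda_i+\lambda_j)t/2$. It suffices to bound the tail of wave $i$ to the right of the cut, and the tail of wave $j$ to the left. The sizes of these tails are as follows.
\begin{itemize}
\item[--] For $K$, a rarefaction, the contact wave and $\omega$, they are $O(e^{-ct})$. Here we use $|m(t,\ell+u_et)|\le C\ve t$.
\item[--] For a shock they are $O(\delta_ie^{-c\delta_it})$, since $|X_i|\le C\ve t$.
\item[--] For a sonic layer they are $O(\delta/(1+\delta t))$.
\end{itemize}
Each of these is $O((1+t)^{-1})$. For a thermal layer the tail is $O(\delta e^{-c\varsigma t})=O(\delta^{-1/4}(1+t)^{-1})$. In that case $\omega=0$, and the other factor in \eqref{pair} is $O(\delta)$.

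$\bullet$ \emph{The layer and the sonic rarefaction in Case C.} We have $\gamma_0\le C(1+x)^{-2}$ and $|U_0-V_0|\le C(1+x)^{-1}$. The function $\gamma_j\le C(1+t)^{-1}$ is supported in $[\ell,\ell+1+t]$, so $|U_j-V_{j-1}|\le C\min\{1,x/(1+t)\}$. Hence \eqref{pair} is $O((1+t)^{-1}\ln(2+t))$ in $L^1\cap L^\infty$.

$\bullet$ \emph{The contact wave and the wall.} By \eqref{weak},
\begin{equation}\label{mwall}
m(t,x)\le Cx-c(\ell+u_*t)+C\sqrt t .
\end{equation}
Also $\ell+u_*t\ge u_*(1+t)$. So for $x\le c'(\ell+u_*t)$, with $c'$ small,
\[
\omega+|U_2-V_1|\le Ce^{-cu_*(\ell+u_*t)}\le C\delta(1+t)^{-2}.
\]
The last step uses $u_*\ge\delta^{5/4}$ and $u_*\ell\ge\delta^{-1/4}$. For larger $x$, the factor $e^{-\sigma x/2}$ obeys the same bound. This settles the pair $(0,2)$ in Case B, where $U_0$ is constant. It also proves the bound on $\omega(t,0)$.

Finally, the rarefactions are constant near $x=0$. Hence $\beta\le C\delta(1+t)^{-2}+C\sum\delta_ie^{-c\delta_it}$.
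\end{proof}

\begin{lemma}\label{resid}
The residual $R=D\bar F-Q(\bar F,\bar F)$ has the form
\[
R=\tilde R+R_2-\sum_{\rm shocks}\dot X_i\,\partial_xF_i,\qquad |\tilde R|_-\le\cR .
\]
\end{lemma}

\begin{proof}
The difference between $R$ and $\sum_i(DF_i-Q(F_i,F_i))$ is
\[
\sum_i(M'[\bar U]-M'[U_i])DU_i-\sum_i(L_{\bar U}-L_{U_i})G_i-\sum_{i\ne j}Q(G_i,G_j).
\]
Its norm $|\cdot|_-$ is at most $C\sum\gamma_i\iota_i$. Now use Lemma \ref{inter} and \eqref{rare}.
\end{proof}

\subsection{Reformulation of the problem}

Put
\[
z=F-\bar F,\qquad a=\int\phi z\,d\xi=U-\bar U,\qquad M=M[U],\qquad g=z-(M-\bar M).
\]
Then $g$ is microscopic, $|z|\sim|a|+|g|$, and
\begin{equation}\label{z}
Dz=L_{\bar U}g+\mathcal Q-R,\qquad \mathcal Q=2Q(M-\bar M,\bar G)+Q\big(2(M-\bar M)+2\bar G+g,\,g\big).
\end{equation}
At $x=0$ we have $z=F-F_0+O(\beta)$, and $F-F_0=0$ for $\xi_1>0$.

We extend $z$, $a$, $g$ and $R$ by zero to $x<0$, and define
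\[
[a]=\|a_x\|_{H^{-1}(\R)},\qquad b(x)=Ja(x)=\int_0^1a(x-x')\,dx' .
\]
Then $b(t,0)=0$. By Plancherel's theorem, $\|b_x\|+\|a-b\|\le C[a]$.

Write $\alpha_i=\alpha_i(a)$. For each shock, the shift is the solution of
\begin{equation}\label{shift}
\dot X_i=\Lambda\bar\alpha_i,\qquad X_i(0)=0,\qquad \bar\alpha_i=\frac1{\delta_i}\int|k_x|\,\alpha_i\,dx ,
\end{equation}
where the large constant $\Lambda$ is fixed in Lemma \ref{entropy}. Given $F$, the right sides are bounded and Lipschitz in the shifts, so this system is uniquely solvable.

Define
\begin{gather*}
d=-\int\frac{gL_{\bar U}g}{\bar M}\,d\xi,\qquad \cD_\partial=\int|\xi_1|\frac{(F-F_0)^2}{\bar M}\Big|_{x=0}d\xi,\\
\cD=\|g\|_+^2+[a]^2+\cD_\partial+\int(\Gamma+\varpi)|a|^2dx,\qquad \cE=\sup_{t\le T}\|z\|^2+\int_0^T\cD\,dt .
\end{gather*}
Let $\cE_1$ be $\cE$ with the term containing $\varpi$ omitted, and let
\[
\cE_0=\sup_{t\le T}\iint\frac{z^2}{\bar M}\,d\xi\,dx+\int_0^T\Big(\cD_\partial+\int(d+\Gamma|a|^2)\,dx\Big)dt\le C\cE_1 .
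\]

\begin{proposition}[A priori estimate]\label{prop}
There are $\ve,C>0$, independent of $T$, such that the following holds. If $\delta\le\ve$ and a solution on $[0,T]$ satisfies
\begin{equation}\label{apriori}
\sup_{t\le T}\|F-M_e\|_\infty\le\ve,\qquad \cE\le\ve^2,
\end{equation}
then $\cE\le C(\|z(0)\|^2+\delta^{1/16})$.
\end{proposition}

\subsection{Energy estimates}

Assume \eqref{apriori}. Then \eqref{weak} holds and $\|z\|_\infty\le C\ve$. By \eqref{Q} and \eqref{shift},
\begin{equation}\label{small}
|\mathcal Q|_-\le C(\gamma|a|+\ve|g|_+),\qquad \delta_i\dot X_i^2+|\dot X_i|\int\gamma_i|a|\,dx\le C\int\gamma_i|a|^2dx .
\end{equation}
We write $o(1)$ for quantities that tend to zero with $\ve$, and $\cN$ for any bound of the form $o(1)\cE+C\delta^{1/16}$. A function of $(t,x)$ is \emph{negligible} if its norm in $L^1((0,T)\times\R_+)$ is at most $\cN$. Put $\sg=|g|_+ +|a|^3$.

\begin{lemma}\label{negl}
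For $0<\varsigma\le C$,
\begin{equation}\label{hardy}
\int\varsigma^2e^{-\varsigma x}(|a|^2+|b|^2)\,dx\le C[a]^2 .
\end{equation}
The following functions are negligible:
\[
|a|^6,\quad o(1)\big(\sg^2+(\Gamma+\varpi)|a|^2\big),\quad \gamma^2|a|^2,\quad \gamma|z|\sg,\quad \cR|z|,\quad \delta\varpi\sg,\quad |\dot X_i|\gamma_i\sg,\quad |R|_-^2 .
\]
\end{lemma}

\begin{proof}
Inequality \eqref{hardy} follows from $|b(x)|\le\sqrt x\,\|b_x\|$, as in \cite{NK}. Next,
\[
\int|a|^6dx\le C\|b\|^4\|b_x\|^2+C\ve^4\|a-b\|^2\le C\ve^4\cD ,
\]
so $\|\sg\|^2\le C\cD$. We have $\gamma^2\le C\delta(\Gamma+\varpi+e^{-\sigma x}+\varsigma^2e^{-\varsigma x})$, where the last term is present only for a thermal layer. With \eqref{hardy}, this handles $\gamma^2|a|^2$ and $\gamma|z|\sg$. Since $\sup|b|\le C\cD^{1/4}$, \eqref{rem} gives
\[
\int\cR|z|\,dx\le C\delta^{1/8}(1+t)^{-13/16}(\cD^{1/4}+\cD^{1/2})\le C\delta^{1/8}\big(\cD+(1+t)^{-13/12}\big).
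\]
The remaining terms are handled by $\|\varpi\|^2\le C(1+t)^{-3/2}$, by $\|\dot X_i\gamma_i\|^2\le C\delta^2\cD$, and by
$|R|_-\le C(\cR+\delta\varpi+\gamma_2|a|+\sum|\dot X_i|\gamma_i)$.
\end{proof}

We next derive an equation for $b$. Let $\mathcal F=\int\xi_1\phi z\,d\xi$ and $\varrho=\int\phi R\,d\xi$. On $\R$, the expression $a_t+\mathcal F_x+\varrho$ is $\mathcal F(t,0)$ times the Dirac mass at $0$. Put $\mathcal F_b=A(\bar U+b)-A(\bar U)$. Applying $J$, we get for $x>0$
\begin{equation}\label{beq}
b_t+(\mathcal F_b+\sj)_x=-J\varrho,\qquad \sj=J(\mathcal F-\mathcal F_b)+(J-1)\mathcal F_b+(1-x)_+\mathcal F(t,0).
\end{equation}
By \eqref{L}, polynomial moments of $g$ are $O(\sqrt d)$. Hence $|\mathcal F-\mathcal F_b|\le C(|a-b|+\sqrt d)$. Also $|\partial_x\mathcal F_b|\le C(|b_x|+\gamma|b|)$ and $|\mathcal F(t,0)|^2\le C(\cD_\partial+\beta^2)$. Therefore
\begin{equation}\label{bt}
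\int_0^T\big(\|\sj\|_{H^1}^2+\|b_t\|^2\big)dt\le C\cE_0+C\int_0^T[a]^2dt+\cN .
\end{equation}
By \eqref{Rd}, we also have $|\varrho|\le C(\cR+\gamma_2|a|+\sum|\dot X_i|\gamma_i)$.

The next lemma expresses that sound waves cross the contact wave and the thermal layer. For a vector $v$, write $\hat v=(A'(\bar U)-\bar u_1)v$. The first component of $\hat a$ is $\rho\psi$, where $\psi=u_1-\bar u_1$.

\begin{lemma}\label{sound}
We have $\int_0^T\!\int\varpi|\hat a|^2\le C\cE_1+\cN$. In the presence of a thermal layer, $\int_0^T\!\int e^{-\varsigma x}\psi^2\le C\varsigma^{-3/2}$.
\end{lemma}

\begin{proof}
Let $\mathsf S(\bar U)$ be the matrix of the scalar product $(\cdot,\cdot)_e$ formed at $\bar U$. It symmetrizes $A'(\bar U)$. Multiply \eqref{beq} by $W\mathsf S\hat b$, where $W_x\ge0$, and integrate. There is no boundary term, because $b(t,0)=0$. We obtain
\begin{align*}
\iint W_x|\hat b|^2\le{}&C\sup_t\|b\|^2+C\iint\Big\{|W_t+\bar u_1W_x||b|^2+|\sj|\big(W_x|b|+|b_x|+\gamma|b|\big)\Big\}\\
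&+C\iint|W|\big(\gamma|b|^2+|b|^2|b_x|+|b||J\varrho|\big)
\end{align*}
for bounded $W$. For the last term we use $\int|b||J\varrho|\le\int|a||\varrho|+C[a]\|\varrho\|$.

First take $W=\int_{-\infty}^m\varpi\,dm'$. Then $W_x=\rho\varpi$, $|W|\le C(1+t)^{-1/2}$, and
\[
|W_t+\bar u_1W_x|\le C(1+t)^{-3/2}+C\ve\varpi,\qquad (1+t)^{-1/2}\gamma_2=\delta\varpi .
\]
The cubic term is at most
\[
C(1+t)^{-1/2}\|b\|^{3/2}\|b_x\|^{3/2}\le C(1+t)^{-2}\|b\|^2+C\|b_x\|^2 .
\]
The other terms are bounded by $C\cE_1+\cN$, by \eqref{small}, \eqref{bt} and Lemma \ref{negl}.

For the thermal layer take $W=-e^{-\varsigma x}$. Now $\gamma_2=0$ and $|\bar u_1|\le C\delta$. By \eqref{hardy}, the integrals in $x$ of $|\bar u_1|W_x|b|^2$ and $\gamma_0|b|^2$ are at most $C(1+\delta/\varsigma)\cD\le C\varsigma^{-1/2}\cD$. Since $|Wb|\le C\varsigma^{-1/2}\|b_x\|$, the cubic term obeys the same bound. As $\cE\le1$, we get $\iint\varsigma e^{-\varsigma x}|\hat b|^2\le C\varsigma^{-1/2}$.

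In both cases $\|a-b\|\le C[a]$ lets us replace $\hat b$ by $\hat a$.
\end{proof}

We now introduce the entropy. Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(f)=1/(1+f)$ for $|f|\le\frac12$, with $\Phi''$ extended continuously by constants. Put
\[
f=z/\bar M,\qquad H=\int\bar M\Phi(f)\,d\xi\sim\int\frac{z^2}{\bar M}\,d\xi,\qquad q=\int\xi_1\bar M\Phi(f)\,d\xi .
\]

\begin{lemma}[Local entropy balance]\label{local}
Up to a negligible function,
\[
\frac{(\Theta H)_t+(\Theta q)_x}{\Theta}=-d+\sum_{\rm acoustic}\Big\{-\frac{N_i}2k_x\alpha_i^2+O(|k_x||a||a^{\perp i}|)\Big\}+\sum_{\rm shocks}N_i\dot X_ik_x\alpha_i ,
\]
where $i$ denotes the family of the profile $k$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Expansions.} Let $\Psi(f)=\Phi(f)-f\Phi'(f)$. The chain rule along characteristics and \eqref{z} give
\begin{equation}\label{id}
H_t+q_x=\int\Phi'(f)(L_{\bar U}g+\mathcal Q-R)\,d\xi+\sum_{i=0}^3\int\Psi(f)M'[\bar U]DU_i\,d\xi .
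\end{equation}
Let $f_0=M/\bar M-1$ and $l=\ln(M/\bar M)$. Note that $l$ is a collision invariant, with $|l|\le C|a|\jx^2$. We claim that
\begin{equation}\label{exp}
\begin{aligned}
&\Phi'(f)=l+g/\bar M+o(1)\sg&&\text{in }L^2(\bar M\,d\xi),\\
&\Phi(f)=(1+f_0)l-f_0+O(|z|\sg),\quad \Psi(f)=l-f_0+O(|z|\sg)&&\text{in }L^1(\jx^3\bar M\,d\xi).
\end{aligned}
\end{equation}
For $g=0$ the formulas are exact on $\{|f_0|\le\frac12\}$. The complement lies in $\{\jx^2\ge c/|a|\}$ and contributes $O(e^{-c/|a|})$.

In general $f=f_0+g/\bar M$. The second line of \eqref{exp} follows from $|\Phi'(f)|+|\Psi'(f)|\le C|f|$ and \eqref{margin}. For the first line, on a ball $|\xi|\le r$ both $f$ and $f_0$ are uniformly $o(1)$, so $\Phi''=1+o(1)$ between them. Outside the ball, \eqref{margin} bounds the norm of $g/\bar M$ by $Ce^{-cr^2}|g|$. This proves \eqref{exp}.

Since $l$ is orthogonal to all collision terms, \eqref{exp} and \eqref{small} give
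\[
\int\Phi'(f)(L_{\bar U}g+\mathcal Q)\,d\xi=-d+o(1)\sg^2+O(\gamma|a|\sg).
\]
The contribution of $\tilde R$ is $O(\cR|z|)$. By \eqref{Rd}, that of $R^d$ is $O(\cR|a|+\delta\varpi\sg)$.

\textbf{Step 2. Acoustic profiles.} Here $k_t=-(\lambda_i+o(1))k_x$. Up to negligible terms, such a profile contributes
\[
-\frac12k_x\int(\xi_1-\lambda_i)\varphi_a^2\varphi_{r_i}M_e\,d\xi
\]
to the sum in \eqref{id}. By \eqref{gnl}, this is the expression in braces. For a shock, \eqref{shock} also gives $\dot X_i\int\Phi'(f)\partial_xF_i\,d\xi=\dot X_ik_x(N_i\alpha_i+o(1)|a|+O(\sg))$.

\textbf{Step 3. Thermal layer.} Its contribution is $\int(l-f_0)\xi_1M'[\bar U]\partial_xU_0\,d\xi$, up to a negligible term. This expression vanishes to second order at $a=0$. The momentum component of $\partial_xU_0$ is zero, since the mass flux is constant. So the expression also vanishes when $u_1=\bar u_1=0$, by oddness in $\xi_1$. It is therefore bounded by
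\[
C|k_x|\big(|a||\psi|+|\bar u_1||a|^2\big),\qquad\text{where }|\bar u_1|\le C(\varsigma+\iota_0).
\]
The second term is negligible by \eqref{thermal}, \eqref{hardy} and Lemma \ref{inter}. For the first, Lemma \ref{sound} gives
\[
\iint|k_x||a||\psi|\le C\delta\Big(\iint\varsigma^2e^{-\varsigma x}|a|^2\Big)^{1/2}\Big(\iint e^{-\varsigma x}\psi^2\Big)^{1/2}\le C\delta\varsigma^{-3/4}\le C\delta^{1/16}.
\]

\textbf{Step 4. Contact wave.} Let $\chi=|\xi-\bar u|^2/(2\bar\theta^2)-5/(2\bar\theta)$, which is $\partial_\theta\ln\bar M$ at fixed pressure and velocity. By \eqref{R2},
\begin{align*}
M'[\bar U]DU_2&=\rho(\xi_1-u_1)\Theta_m\chi\bar M+O(\delta\varpi+\cR)\jx^3\bar M,\\
R_2-R^d&=\big\{\rho(\xi_1-u_1)-\bar\rho(\xi_1-\bar u_1)\big\}\Theta_m\chi\bar M+O(\delta\varpi|a|+\cR).
\end{align*}
The first error is pointwise, and the second is in $|\cdot|_-$. The expression in braces is $O(|a|\jx)$, and $(\xi_1-\bar u_1)\chi\bar M$ is microscopic. Hence, when we insert \eqref{exp}, the terms containing $l$ cancel. Up to negligible terms there remains
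\[
-\rho\Theta_m\int(M-\bar M)(\xi_1-u_1)\chi\,d\xi=-\Theta_x\frac{(p-\bar p)\psi}{\bar\theta^2}.
\]
On the other hand, \eqref{exp} gives
\begin{equation}\label{flux}
q-u_1H=(p-\bar p)\psi/\bar\theta+O(|z|\sg),
\end{equation}
and $\Theta_tH+\Theta_xq=\Theta_x(q-u_1H)+O(\delta\varpi H)$. Since $|\Theta_x||\Theta-\bar\theta|\le\cR$, the weight $\Theta$ cancels the remaining term.
\end{proof}

For $0<\eta<1$, let $a^\eta$ be the part of $a$ with frequencies $|\zeta|\le\eta$. Below, $C$ does not depend on $\eta$, but $\cN$ may.

\begin{lemma}[Dissipation]\label{diss}
We have
\begin{equation}\label{E1}
\cE_1\le C(\cE_0+\|z(0)\|^2)+\cN ,
\end{equation}
and for every $t\le T$,
\begin{equation}\label{sharp}
\int_0^t\!\!\int_\R\cB(a^\eta_x)\le\int_0^t\!\!\int d+C\eta^{1/2}\cE+\cN .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Constant coefficients.} The function $P=M[\bar U+b]-\bar M-M_e'b$ is microscopic and vanishes at $x=0$. It satisfies $|DP|_-\le C\ve(|b_t|+|b_x|)+C\gamma|b|$. Write $z-P=M_e'a+\tilde g$. Then $\tilde g=g+O(\ve|a-b|)$ is microscopic. By \eqref{z}, \eqref{bt} and Lemma \ref{negl}, we have on the whole line
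\begin{equation}\label{const}
D(M_e'a+\tilde g)=L_e\tilde g+S+\xi_1z(t,0)\,\boldsymbol\delta_{x=0},\qquad \int_0^T\|S\|_-^2dt\le\cN ,
\end{equation}
where $\boldsymbol\delta_{x=0}$ is the Dirac mass. By \eqref{margin},
\begin{equation}\label{dd}
-\int\frac{\tilde gL_e\tilde g}{M_e}\,d\xi=d+o(1)(|g|_+^2+|a-b|^2).
\end{equation}

\textbf{Step 2. Fluid part.} We use the thirteen-moment argument of \cite{Kaw}. With $w=(\xi-u_ee_1)/\sqrt{\theta_e}$, write $\varphi_a=a_\rho+a_u\cdot w+a_\theta(|w|^2-3)/2$, and put $a'=(a_u,a_\theta)$. Test \eqref{const} with $\phi$, and with suitable positive multiples of
\[
w_1^2-|w|^2/3,\qquad w_1w_2,\qquad w_1w_3,\qquad w_1(|w|^2-5).
\]
Let $\mathsf m$ denote the last four moments of $\tilde g$. We find that the three expressions
\[
a_t+A'(U_e)a_x,\qquad \mathsf m_t+a'_x,\qquad (\partial_t+u_e\partial_x)a_{u_1}+\sqrt{\theta_e}\,(a_\rho+a_\theta)_x
\]
are bounded in $H^{-1}$ by a function $\mathsf e(t)\ge\|\mathsf m\|$ with $\int_0^T\mathsf e^2\le C\cE_0+\cN$. In particular $\|a_t\|_{H^{-1}}\le C([a]+\mathsf e)$. Pair the second expression with $a'_x$ and the third with $\partial_xa_\rho$ in $H^{-1}$. This gives
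\begin{align*}
\tfrac{d}{dt}(\mathsf m,a'_x)_{H^{-1}}+[a']^2&\le C\mathsf e\,([a]+\mathsf e),\\
\tfrac{d}{dt}(a_{u_1},\partial_xa_\rho)_{H^{-1}}+c[a_\rho]^2&\le C([a']+\mathsf e)([a]+\mathsf e).
\end{align*}
Both scalar products are $O(\cE_0)$. Adding a small multiple of the second inequality to the first, we get $\int_0^T[a]^2\le C\cE_0+\cN$.

\textbf{Step 3. Large velocities.} The function $h=\tilde g+M_e'(a-b)$ solves $Dh=L_e\tilde g+S-M_e'Db$ for $x>0$. Its incoming data are $O(\beta)$. Multiply by $h/\mu$ and use the second inequality in \eqref{L}:
\[
\tfrac d{dt}\|h\|^2+c\|\tilde g\|_+^2\le C\big([a]^2+\|b_t\|^2+\|S\|_-^2+\beta^2\big).
\]
Since $\|z\|\le\|h\|+C\|a\|$, Step 2 and \eqref{bt} now give \eqref{E1}.

\textbf{Step 4. Low frequencies.} Test \eqref{const} with $-\cT a^\eta_x/M_e$. The term $M_e'a_t$ drops out, and the term $\xi_1M_e'a_x$ gives $\iint\cB(a_x^\eta)$. By the Cauchy--Schwarz inequality and \eqref{dd}, the collision term is at most $\frac12\iint\cB(a^\eta_x)+\frac12\iint d+\cN$. In the term $D\tilde g$ we integrate by parts, using
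\[
\|a_x^\eta\|\le\eta\|a\|,\qquad \|a^\eta_{xx}\|+\|a^\eta_{xt}\|\le C\eta([a]+\mathsf e).
\]
It contributes at most $C\eta\cE+\cN$. Since $|a^\eta_x(t,0)|\le C\eta^{1/2}[a]$, the Dirac mass contributes at most $C\eta^{1/2}\cE+\cN$. The source contributes at most $\eta\cE+\cN$. This proves \eqref{sharp}.
\end{proof}

\begin{lemma}[Entropy estimate]\label{entropy}
If $\Lambda$ is large enough, then $\cE_0\le C\|z(0)\|^2+C\eta^{1/2}\cE+\cN$.
\end{lemma}

\begin{proof}
We use a weight of the type introduced in \cite{Goodman,KV},
\[
\mathsf w=\theta_e^{-1}\exp\Big(\Lambda\sum_{\rm acoustic}\pm|k-k_{\rm left}|\Big).
\]
Here $k_{\rm left}$ is the left end value of the profile. The sign is $+$ for family $3$ and $-$ for family $1$. Then $\mathsf w\Theta=1+o(1)$. By \eqref{exp},
\[
q-\lambda_iH=\tfrac12\big(a,(A'(U_e)-\lambda_i)a\big)_e+o(1)|a|^2+O(|z|\sg).
\]
As $\lambda_1$ and $\lambda_3$ are the extreme eigenvalues, $\Theta(\mathsf w_tH+\mathsf w_xq)\le-c\Lambda\sum|k_x||a^{\perp i}|^2$ up to negligible terms. At the wall, $q\le-c\cD_\partial+C\beta^2$.

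Now integrate Lemma \ref{local} with the weight $\mathsf w\Theta$, and use Young's inequality. For large $\Lambda$, and up to terms whose time integral is at most $\cN$,
\begin{multline}\label{ent}
\frac d{dt}\int\mathsf w\Theta H+\int d+c\cD_\partial+c\int\Gamma|a|^2+c\Lambda\sum_{\rm acoustic}\int|k_x||a^{\perp i}|^2+\Lambda\sum_{\rm shocks}N_i\delta_i\bar\alpha_i^2\\
\le\frac35\sum_{\rm shocks}N_i\int|k_x|\alpha_i^2 .
\end{multline}
We used here that $k_x\ge0$ for rarefactions and sonic layers.

Let $\mathcal I_1=(-\infty,\ell+u_et)$ and $\mathcal I_3=(\ell+u_et,\infty)$. For an $i$-shock, $\int_{\mathcal I_i}|k_x|\ge\delta_i/2$, and $|k_x|\le\cR$ outside $\mathcal I_i$. We use the inequality \cite{KV}
\[
\int_{k_1}^{k_2}|h-\langle h\rangle|^2dk\le\frac12\int_{k_1}^{k_2}(k-k_1)(k_2-k)|h_k|^2dk ,
\]
where $\langle h\rangle$ is the mean of $h$. Take $k$ as the variable on $\mathcal I_i$, and diagonalize $\cB$. Then \eqref{shock} gives
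\[
\int_{\mathcal I_i}|k_x|\,\cB(a^\eta-\langle a^\eta\rangle)\,dx\le(1+O(\delta))\,\kappa_i\int_{\mathcal I_i}\cB(a^\eta_x)\,dx .
\]
We have $\cB(v)\ge\frac9{10}\kappa_iN_i\alpha_i(v)^2-C|v^{\perp i}|^2$. Also $\int|k_x||a-a^\eta|^2\le C\delta^2\eta^{-2}[a]^2$. Hence, again up to negligible terms,
\[
N_i\int|k_x|\alpha_i^2\le\frac54\int_{\mathcal I_i}\cB(a^\eta_x)+C\int|k_x||a^{\perp i}|^2+C\delta_i\bar\alpha_i^2 ,
\]
with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that \eqref{ent} absorbs the last two terms. The intervals $\mathcal I_1,\mathcal I_3$ are disjoint, so what remains on the right of \eqref{ent} is at most $\frac34\int_\R\cB(a^\eta_x)$. Integrate in time and apply \eqref{sharp}.
\end{proof}

It remains to estimate the term produced by the contact wave. The next lemma is a version of the heat kernel estimate of \cite{HLM} that needs no derivative of the solution.

\begin{lemma}\label{heat}
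$\displaystyle\int_0^T\!\!\int\varpi|a|^2\le C\cE_1+\cN$.
\end{lemma}

\begin{proof}
We may assume $u_*>0$.

\textbf{Step 1. Transported densities.} Let
\[
h=\Big(\rho u_2,\ \rho u_3,\ \tfrac32p+\tfrac12\rho|u-u_ce_1|^2+p_c-\tfrac52\rho\Theta-\Theta H\Big).
\]
We claim that
\begin{equation}\label{h}
h_t+(u_1h+\sj_1)_x=\Sigma,\qquad |\sj_1|\le C(\sg+\gamma_2|a|+\iota_2),\qquad \iint|\Sigma|\le C\cE_1+\cN .
\end{equation}
For the first two components this is conservation of momentum. For the third we list the fluxes relative to $u_1$.
\begin{itemize}
\item[--] The density $\frac32p+\frac12\rho|u-u_ce_1|^2+p_c$ is conserved. Up to a constant, its flux is $(p-p_c)(u_1-u_c)-\kappa\Theta_m+O(|g|+\iota_2)$.
\item[--] The density $\frac52\rho\Theta$ is conserved, with flux $-\kappa\Theta_m$.
\item[--] By \eqref{flux}, $\Theta H$ has flux $(p-p_c)(u_1-u_c)+O(\sg+\gamma_2|a|+\iota_2)$. Its source is bounded by Lemma \ref{local} and \eqref{small}.
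\end{itemize}
This proves \eqref{h}. Moreover
\begin{equation}\label{hPi}
h=\Pi a+O(\ve|z|+\gamma_2^2+\iota_2),
\end{equation}
where $\Pi$ is the differential of $(\rho u_2,\rho u_3,\frac32p-\frac52\theta_e\rho)$ at $U_e$. It is injective on the kernel of $A'(U_e)-u_e$.

\textbf{Step 2. The weighted mean.} Put $s=1+t$ and $Y=\int\omega h\,dx$. Then $|Y|\le Cs^{-1/4}(\|z\|+\delta^{1/8})$. Since $\omega_t+u_1\omega_x=(4c_0\rho)^{-1}\partial_x\omega_m$, we have
\[
Y'=Y_1+\int\omega\Sigma\,dx,\qquad Y_1=\frac1{4c_0}\int\frac h\rho\,\partial_x\omega_m\,dx+\int\omega_x\sj_1\,dx+O(\omega(t,0)).
\]
In the first integral of $Y_1$ write $h/\rho=\Pi b/\rho_e+O(|a-b|+\ve|z|+\gamma_2^2+\iota_2)$, and integrate the term $\Pi b$ by parts. We have $\|\omega_m\|\le Cs^{-3/4}$ and $\int\omega_{mm}^2/\omega\le Cs^{-2}$. With Lemma \ref{inter}, this gives
\[
s^{3/2}|Y_1|^2\le C\big([a]^2+\|\sg\|^2\big)+o(1)\int\varpi|a|^2+C\delta^{1/4}s^{-9/8}.
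\]
Now integrate $(s^{1/2}|Y|^2)'=\frac12s^{-1/2}|Y|^2+2s^{1/2}Y\cdot Y'$. Using $s^{1/2}\omega\le1$, $|Y|\le C$ and Young's inequality, we obtain
\[
\int_0^Ts^{-1/2}|Y|^2dt\le C\cE_1+\cN .
\]

\textbf{Step 3.} By \eqref{mwall}, $\int_0^\infty\omega\,dx\sim1$. Since $|b(x)-b(x')|^2\le|x-x'|\|b_x\|^2$,
\[
\int\varpi|a|^2\le Cs^{-1/2}\Big|\int\omega a\Big|^2+C[a]^2 .
\]
Every vector satisfies $|v|\le C(|\Pi v|+|(A'(U_e)-u_e)v|)$. Applying this to $\int\omega a$ and using \eqref{hPi}, we get
\[
s^{-1/2}\Big|\int\omega a\Big|^2\le Cs^{-1/2}|Y|^2+C\int\varpi|\hat a|^2+o(1)\cD+C\delta^{1/4}s^{-2}.
\]
Step 2 and Lemma \ref{sound} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Lemmas \ref{heat}, \ref{diss} and \ref{entropy} give
\[
\cE\le C\|z(0)\|^2+(C\eta^{1/2}+o(1))\cE+C_\eta\delta^{1/16}.
\]
Choose first $\eta$ and then $\ve$ small.
\end{proof}

\subsection{Pointwise estimate and proof of the theorem}

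We conclude with the $L^2$--$L^\infty$ argument of Guo \cite{Guo}. Let $\|h\|_{\rm ul}^2=\sup_{x\ge0}\int_x^{x+1}|h|^2dx'$.

\begin{lemma}\label{sup}
Let $\|F-M_e\|_\infty$ and $\|\hat F-M_e\|_\infty$ be small on $[0,t]$. Put $h=F-\hat F$ and $\hat R=D\hat F-Q(\hat F,\hat F)$, and let $h_b$ be the incoming trace of $h$. Then
\begin{align*}
\|h(t)\|_\infty\le{}&Ce^{-ct}\|h(0)\|_\infty+C\sup_{s\le t}e^{-c(t-s)}\big(|h_b(s)|_\infty+\|\jx^{-1}\hat R(s)\|_\infty\big)\\
&+C\int_0^te^{-c(t-s)}\|h(s)\|_{\rm ul}\,ds .
\end{align*}
\end{lemma}

\begin{proof}
We have $Dh+\nu h=\cK h+Q(F+\hat F-2\mu,h)-\hat R$. On $\mathsf h=\jx^4\mu^{-1/2}h$, the operator $\cK$ acts by a kernel $\mathsf k$ with $\int|\mathsf k(\xi,\xi')|\,d\xi'\le C/\jx$; see \cite{Guo}. Integrate along the backward characteristic until it meets $t=0$ or $x=0$, and insert the resulting formula once into itself.

Let $\mathsf N=\sup_{s\le t}e^{-c(t-s)}\|h(s)\|_\infty$, with $c$ small. The data and $\hat R$ give the first line of the estimate. By \eqref{Q}, the term containing $Q$ is at most $\mathsf N/4$; this is the last smallness condition on $\tau-1$. The remaining term is at most
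\[
\int_0^t\!\!\int_0^se^{-3c(t-s')}\iint|\mathsf k(\xi,\xi')\mathsf k(\xi',\xi'')|\,\big|\mathsf h\big(s',x-\xi_1(t-s)-\xi_1'(s-s'),\xi''\big)\big|\,d\xi''d\xi'ds'ds ,
\]
with $\mathsf h=0$ for $x<0$. Up to an error $\mathsf N/4$, we may replace $\mathsf k$ by a bounded kernel with compact support, and keep $s-s'$ bounded below. Then the space variable of $\mathsf h$ can replace $\xi_1'$ as a variable of integration. The Cauchy--Schwarz inequality gives the last term of the estimate. The same bound holds at all earlier times, so $\mathsf N/2$ is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. Global existence.} The local theory is standard; see \cite{Guo}. If $\|F(t_0)-M_e\|_\infty+\delta$ is small, the iteration $DF^{n+1}+\nu[F^n]F^{n+1}=Q^+(F^n,F^n)$ gives a unique nonnegative mild solution on a time interval of fixed length. There $\|F-M_e\|_\infty\le C(\|F(t_0)-M_e\|_\infty+\delta)$. The $L^2$ identity for $F-M[U_+]$ and \eqref{Q} show that $\cE$ is finite and continuous in $T$.

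The waves start at distance $\ell$ from the wall. Their tails, and those of the layer, are controlled by \eqref{thermal}, \eqref{sonic} and \eqref{shock}. Hence
\[
\|\bar F(0)-M[U_+]\|^2\le C(\delta^2\ell+\delta^{3/4})\le C\delta^{1/2}.
\]
As long as \eqref{apriori} holds, Proposition \ref{prop} therefore gives $\cE\le C\delta_0^{1/16}$. Lemma \ref{sup} with $\hat F=M_e$ then gives $\|F-M_e\|_\infty\le C\delta_0^{1/32}$. For small $\delta_0$ these bounds improve \eqref{apriori} by any prescribed factor. So the solution is global, and $\int_0^\infty\cD\,dt<\infty$.

\textbf{Step 2. Convergence.} By \eqref{small}, $\dot X_i\in L^2(0,\infty)$. By \eqref{shift} and the conservation law for $a$, the function $\dot X_i$ is Lipschitz. Hence $\dot X_i\to0$.

Let $\hat F_i=F_i$ for the layer and the shocks, and $\hat F_i=M[U_i]$ for the other waves. Put $\hat F=\hat F_0+\sum_{i=1}^3(\hat F_i-M[V_{i-1}])$. Its residual is
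\[
\hat R=\sum_{i=1}^3\big(D\hat F_i-Q(\hat F_i,\hat F_i)\big)-2\sum_{i<j}Q\big(\hat F_i-M[V_i],\,\hat F_j-M[V_{j-1}]\big).
\]
By Lemma \ref{point} and the tail bounds in the proof of Lemma \ref{inter}, each product $|\hat F_i-M[V_i]|_\infty|\hat F_j-M[V_{j-1}]|_\infty$ tends to zero uniformly in $x$. Consequently $\|\jx^{-1}\hat R\|_\infty$, $\|\hat F-\bar F\|_\infty$ and the incoming trace of $F-\hat F$ all tend to zero. Moreover
\[
\|z\|_{\rm ul}\le C\big(\|g\|+\|a-b\|+\sup|b|\big)\le C(\cD^{1/2}+\cD^{1/4}),\qquad \cD\in L^1(0,\infty).
\]
Lemma \ref{sup} now gives $\|F(t)-\hat F(t)\|_\infty\to0$.

Finally, the smooth rarefaction waves converge uniformly to the centered ones. Since $(\rho u_1)(t,0)-\rho_*u_*\in L^2(0,\infty)$, we have $m-\tilde m=o(\sqrt t)$ uniformly in $x$. Thus $\|\hat F_i-F_i^\infty\|_\infty\to0$ for $i=1,2,3$, and \eqref{limit} follows.
\end{proof}

\end{document}
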